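\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\PP{\mathbb P}
\def\HH{\mathbb H}
\def\cF{\mathcal F}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cL{\mathcal L}
\def\cO{\mathcal O}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\conn}{conn}

\begin{document}

\title{A nearly cubic bound in the toral rank problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Halperin's toral rank conjecture predicts that a finite complex with an almost free action of an $r$-torus has total rational Betti number at least $2^r$. The unconditional lower bounds known so far are linear in $r$. We prove a bound of order $r^3/(\ln r)^2$. It holds, over any field, for the rank of a differential graded module with finite dimensional cohomology over a polynomial ring. The proof shows that a module of small rank can be contracted, at most points, by a homotopy which moves degrees very little. For this we combine the Frobenius morphism with Chebyshev polynomials. We apply the result to pointed mapping spaces which need not be $H$-spaces.

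\medskip\noindent
\textbf{AMS Classification}\quad 55P62, 57S15, 13D22

\noindent
\textbf{Keywords}\quad Toral rank, differential graded modules, mapping spaces, Haefliger model
\end{abstract}

\section{Introduction}

Let $X$ be the total space of a principal fibration whose fibre is rationally a product of $r$ odd spheres and whose base has finite dimensional rational cohomology. If the fibration is trivial, then $\dim H^*(X;\Q)\geq 2^r$. We are interested in how much of this cohomology survives in general.

The question arises for the pointed mapping spaces of Y.~F\'elix and D.~Tanr\'e \cite{FT}. They look for conditions under which such a space is an $H$-space, and so has free cohomology. When it is not, they decompose it, under a connectivity hypothesis, into a tower of fibrations with products of Eilenberg--MacLane spaces as fibres. The classical form of the question is the \emph{toral rank conjecture} of S.~Halperin \cite{Hal}: if the torus $T^r$ acts on a finite complex $X$ with finite isotropy groups, then $\dim H^*(X;\Q)\geq 2^r$. It is the second of the open problems in \cite[Section~39]{FHT}; see also \cite[Chapter~7]{FOT}. Our main result is:

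\begin{theorem}\label{thm:top}
Let $X\to E\to B$ be a fibration of connected spaces. Suppose that $B$ is simply connected, that $H^*(B;\Q)$ is a polynomial algebra on $r\geq 2$ generators, and that $H^*(E;\Q)$ is finite dimensional. Then
$$\dim H^*(X;\Q)\;\geq\;\frac{r^3}{4000\,(\ln r)^2}\,.$$
In particular, this holds for every non-empty finite $T^r$-CW-complex $X$ with finite isotropy groups.
\end{theorem}

This does not settle the conjecture. However, to our knowledge, all earlier bounds valid without further hypothesis on $X$ or on the action are linear in $r$. C.~Allday and V.~Puppe obtained $2r$, and $2(r+1)$ for $r\geq 3$, see \cite{AP,Pup}, and M.~Amann \cite{Ama} obtained $2(r+\lfloor r/3\rfloor)$. Theorem~\ref{thm:top} is stronger than these once $r$ exceeds several hundred; we have not tried to optimise the constant. The bounds of L.~Zoller \cite{Zol}, which use Boij--S\"oderberg theory, depend on the dimension of $X$. The value $2^r$ is known under formality hypotheses, as a consequence of M.~Walker's theorem \cite{Wal,AZ}. K.~VandeBogert \cite{Van} has recently proved the algebraic form of the conjecture in characteristic~$2$.

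Theorem~\ref{thm:top} follows from a statement on differential graded modules.

\begin{theorem}\label{thm:alg}
Let $K$ be a field and let $R=K[t_1,\dots,t_r]$, $r\geq 2$, with generators of positive even degrees and zero differential. If $M$ is a differential graded $R$-module with $0<\dim H(M)<\infty$, then
$$\dim \Tor^R(M,K)\;\geq\;\frac{r^3}{4000\,(\ln r)^2}\,.$$
\end{theorem}

Linear bounds in this setting are given in \cite{ABI}. The value $2^r$ is false here: S.~Iyengar and M.~Walker \cite{IW} have counterexamples for $r\geq 8$ in every characteristic other than $2$.

One step of the proof gives, by itself, a bound in terms of dimension and connectivity. It grows faster than any power of $r$ when $(n+r)/q=o(r^2/(\ln r)^2)$.

\begin{proposition}\label{prop:conn}
In the situation of Theorem~\ref{thm:top}, suppose that $H^i(X;\Q)=0$ for $0<i<q$ and for $i>n$, where $q\geq 1$. Then
$$\dim H^*(X;\Q)\;\geq\;\frac1{2r}\,\exp\Big(2(r-1)\sqrt{\frac{q}{n+r}}\,\Big).$$
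\end{proposition}

The proof of Theorem~\ref{thm:alg} runs as follows. The minimal resolution of $M$ becomes contractible when the $t_i$ are evaluated at a point other than the origin. If its rank is polynomial in $r$, we show that on a large linear subspace one can choose contractions which raise degrees by only a fraction $O((\ln r/r)^2)$ of the range of degrees of the generators. Then either the resolution breaks into two pieces, and we use induction, or that range contains on the order of $r^2/(\ln r)^2$ disjoint intervals, each carrying on the order of $r$ generators.

Several ingredients have earlier sources. We test a complex against line bundles coming from a product of projective lines, as in the work of D.~Eisenbud with F.-O.~Schreyer \cite{ES} and with D.~Erman \cite{EE}. The use of Frobenius to control their cohomology on an arbitrary variety is the idea of the lim Ulrich sequences of S.~Iyengar, L.~Ma and M.~Walker \cite{IMW}. Chebyshev polynomials play a similar role in bounds for the multiplicity of a root of a polynomial with small coefficients \cite{BEK}. The step which gives the cubic bound is to apply these tools to the identity in the endomorphism complex.

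Section~\ref{sec:min} introduces minimal complexes and their contractions. Section~\ref{sec:lines} recalls an estimate for the cohomology of line bundles, from which Section~\ref{sec:ineq} derives the main inequality. The three results above are proved in Section~\ref{sec:proof}. In Section~\ref{sec:map} we return to mapping spaces.

Throughout, differentials have degree $+1$, and $\dim$ of a graded vector space means total dimension. For a coherent sheaf we write $h^l=\dim H^l$.

\section{Minimal complexes and their contractions}\label{sec:min}

Let $R=K[t_1,\dots,t_r]$ with all $t_i$ of degree $2$. A \emph{minimal complex} on $r$ variables is a differential graded $R$-module $F=(R\otimes H,d)$, where $H$ is a non-zero finite dimensional $\Z$-graded vector space and $d(H)\subset R^{+}\otimes H$. Its \emph{rank} is $\dim H$. Its \emph{width} is the difference between the largest and the smallest degree occurring in $H$.

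The component of $d$ from $H^c$ to $R\otimes H^{c'}$ is a matrix of homogeneous polynomials of degree $(c+1-c')/2$. It vanishes unless $c-c'$ is odd and positive. In particular, $F_{<a}=R\otimes H^{<a}$ is a subcomplex for every $a$. Evaluating the entries at $\xi\in K^r$ gives a $\Z/2$-graded complex $F(\xi)=(H,d_\xi)$.

\begin{definition}
A minimal complex $F$ is \emph{admissible} if $K$ is algebraically closed of characteristic $p>0$ and $F(\xi)$ is acyclic for every $\xi\in K^r\setminus\{0\}$.
\end{definition}

\begin{proposition}\label{prop:red}
Let $M$ be as in Theorem~\ref{thm:alg}. There is an admissible complex on $r$ variables, possibly over another field, whose space $H$ has the same dimension as $\Tor^R(M,K)$ in each degree.
\end{proposition}

\begin{proof}
Since $H(M)$ is bounded below, $M$ has a minimal semifree resolution $F=R\otimes H$, see \cite[Appendix]{FHT88}. Here $H=\Tor^R(M,K)$. This space is non-zero because $H(M)\neq 0$, and the Koszul resolution of $K$ shows that it is finite dimensional. If $t_i$ has degree $2e_i$, we adjoin an $e_i$-th root of $t_i$. This is a finite free extension of $R$, so it preserves $H$, minimality, and the finiteness of cohomology. We may therefore suppose that all $t_i$ have degree $2$.

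The complex $\End_R(F)$ has a finite filtration whose quotients are shifts of $F$, so its cohomology is finite dimensional. Hence there are an integer $N$ and $R$-linear maps $h_i$ with
$$dh_i+h_id=t_i^N\,{\rm id},\qquad 1\leq i\leq r.$$
In a homogeneous basis of $H$, the coefficients of $d$ and of the $h_i$ lie in a finitely generated subring of $K$. We reduce them modulo a maximal ideal of this subring, whose residue field is finite, and pass to an algebraic closure. The result is a minimal complex satisfying the same equations. It is acyclic at every $\xi\neq 0$, since some coordinate of $\xi$ is invertible.
\end{proof}

\begin{definition}
Let $F$ be admissible and let $\xi\neq 0$. The \emph{reach} $\lambda(\xi)$ is the least integer $L$ for which there is an odd linear map $h\colon H\to H$ with
$$d_\xi h+hd_\xi={\rm id}\qquad\text{and}\qquad h(H^c)\subset H^{\leq c+L}\ \text{ for all } c.$$
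\end{definition}

The reach is at most the width. It is at least $1$, because $d_\xi$ lowers degrees.

\begin{example}
The Koszul complex on a regular sequence of $r$ polynomials of degree $D$ has generators in the degrees $j(2D-1)$, $0\leq j\leq r$. Its rank is $2^r$, its width is $r(2D-1)$, and its reach is $2D-1$ at every point.
\end{example}

A uniform bound on the reach has two consequences.

\begin{proposition}\label{prop:reach}
Let $F$ be an admissible complex on $r$ variables, and let $L$ be a real number with $\lambda(\xi)\leq L$ for all $\xi\neq 0$.
\begin{enumerate}
\item If $H^c\neq 0$, then $\sum_{|c'-c|\leq L}\dim H^{c'}\geq r+1$. In particular, every admissible complex has rank at least $r+1$.
\item If $c<c'$ are consecutive among the degrees occurring in $H$ and $c'-c>L$, then $F_{<c'}$ and $F/F_{<c'}$ are both admissible.
\end{enumerate}
\end{proposition}

\begin{proof}
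(1) Fix a homogeneous basis of $H$ and a basis vector $v$ of degree $c$. For each other basis vector $v'$ of degree in $[c-L,c+L]$, at most one of the two entries of $d$ between $v$ and $v'$ is non-zero. Suppose that there are fewer than $r$ such vectors $v'$. These entries are then fewer than $r$ homogeneous polynomials of positive degree, so they have a common zero $\xi\neq 0$.

Let $h$ be a contraction of $F(\xi)$ raising degrees by at most $L$. By the choice of $\xi$, the coefficient of $v$ vanishes on $d_\xi(H^{\leq c+L})$, and hence on $d_\xi hv$. Also $d_\xi v\in H^{<c-L}$, so $hd_\xi v\in H^{<c}$. This contradicts $v=d_\xi hv+hd_\xi v$.

(2) A contraction raising degrees by at most $L$ preserves $H^{\leq c}=H^{<c'}$. It therefore contracts both the subcomplex and the quotient.
\end{proof}

\section{Line bundles from a product of projective lines}\label{sec:lines}

In this section $K$ is algebraically closed. For $b\in\Z^k$, we denote by $\cO(b)$ the corresponding line bundle on $(\PP^1)^k$. We need the following standard fact \cite[VI.2.15]{Kol}: if $\mathcal C$ is a coherent sheaf on a projective scheme over $K$, with support of dimension at most $s$, and $\cL$ is any line bundle, then $h^l(\mathcal C\otimes\cL^m)=O(m^s)$ for all $l$.

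\begin{proposition}\label{prop:lines}
Let $Z\subset\PP^{r-1}$ be an irreducible closed subvariety of dimension $k\geq 1$. There are an integral projective variety $Z'$ and finite surjective morphisms $g\colon Z'\to Z$ and $\pi\colon Z'\to(\PP^1)^k$ with $g^*\cO_Z(1)\cong\pi^*\cO(1,\dots,1)$. Let $e$ be the degree of $\pi$. For fixed $b\in\Z^k$ and $m\to\infty$, we have
$$h^l(\pi^*\cO(mb))\leq e\,m^k\prod_i|b_i|+O(m^{k-1})\qquad\text{for all } l.$$
If all $b_i$ are positive, we also have
$$h^0(\pi^*\cO(mb))\geq e\,m^k\prod_i b_i-O(m^{k-1}).$$
\end{proposition}

\begin{proof}
A general linear projection $Z\to\PP^k$ is finite and surjective. So is the map $(\PP^1)^k\to\PP^k$ which multiplies $k$ binary linear forms, and this map pulls $\cO(1)$ back to $\cO(1,\dots,1)$. We take for $Z'$ a $k$-dimensional irreducible component of the fibre product, with its reduced structure.

For $N$ large, the sheaf $\pi_*\cO_{Z'}\otimes\cO(N,\dots,N)$ has $e$ global sections which form a basis at the generic point. They give an exact sequence
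$$0\to\cO(-N,\dots,-N)^{\oplus e}\to\pi_*\cO_{Z'}\to\mathcal C\to 0,$$
where the support of $\mathcal C$ has dimension less than $k$. We tensor it with $\cO(mb)$. The middle term then has the cohomology of $\pi^*\cO(mb)$, because $\pi$ is finite. The cohomology of the right term has dimension $O(m^{k-1})$. By the K\"unneth formula, the cohomology of the left term has total dimension $e\prod_i|mb_i-N+1|$, and it lies in degree $0$ when all $mb_i\geq N$. Both estimates follow.
\end{proof}

\section{An inequality for the degrees of the generators}\label{sec:ineq}

Let $F$ be an admissible complex. We associate to it an unbounded complex $\cE$ of vector bundles on $\PP^{r-1}$, with
$$\cE^n=\bigoplus_{c\equiv n\ ({\rm mod}\ 2)}H^c\otimes\cO\Big(\frac{n-c}2\Big).$$
The differential is given by the matrix of $d$. This makes sense because an entry from $H^c$ to $H^{c'}$ has degree $(n+1-c')/2-(n-c)/2$. At a point $[\xi]$, the fibre of $\cE$ is the $2$-periodic complex determined by $F(\xi)$. The subcomplex $F_{<a}$ gives a subcomplex $\cE_{<a}$, which is a direct summand in each degree.

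An element $u\in H^0$ with $du=0$ defines a global cocycle of $\cE_{<a}^0$ for each $a\geq 1$. Whether $u$ is a coboundary in $F_{<a}(\xi)$ depends only on $[\xi]$. The set of points where this happens is constructible, since it is defined by the equality of the ranks of two maps of vector bundles.

\begin{proposition}\label{prop:ineq}
Let $F$ be admissible, let $u\in H^0$ satisfy $du=0$, and let $a\geq 1$ be an integer. Let $Z\subset\PP^{r-1}$ be an irreducible closed subvariety of dimension $k\geq 1$. Suppose that $u$ is not a coboundary in $F_{<a}(\xi)$ for any $[\xi]$ in some non-empty open subset of $Z$. Then, for all positive real numbers $\rho_1,\dots,\rho_k$, the polynomial $P(x)=\prod_i(1-x/\rho_i)$ satisfies
\begin{equation}\label{eq:main}
1\;\leq\;\sum_{c\geq a}\dim H^c\sum_{\substack{0\leq l\leq k\\ c+l\ {\rm odd}}}|P(c+l+1)|.
\end{equation}
\end{proposition}

\begin{proof}
By continuity, we may suppose that each $\rho_i$ belongs to $2\Z[1/p]$. Let $Z'$, $g$, $\pi$ and $e$ be as in Proposition~\ref{prop:lines}. Let $q$ be a power of $p$ such that all $q\rho_i/2$ are integers, and let $\Phi\colon Z'\to Z'$ be the absolute $q$-th power Frobenius. We set
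$$\cL=\pi^*\cO\Big(\frac{q\rho_1}2,\dots,\frac{q\rho_k}2\Big),\qquad \cG=\cL\otimes\Phi^*g^*(\cE|_Z),$$
and we define $\cG_{<a}$ from $\cE_{<a}$ in the same way. Since $\Phi^*$ raises a line bundle to its $q$-th power, each basis vector of $H^c$, with $c\equiv n$ modulo $2$, contributes to $\cG^n$ the summand
\begin{equation}\label{eq:summand}
\pi^*\cO\Big(\frac{q(\rho_1+n-c)}2,\dots,\frac{q(\rho_k+n-c)}2\Big).
\end{equation}

At a closed point $z$, the fibre of $\cG$ is obtained from the fibre of $\cE$ at $g(z)$ by extension of scalars along the automorphism $x\mapsto x^q$ of $K$. It is therefore exact. A complex of vector bundles which is exact on all closed fibres is exact, by Nakayama's lemma. Hence $\cG$ is exact.

We compute hypercohomology $\HH$ with the alternating \v Cech complex of a finite affine cover of $Z'$. The \v Cech degree is bounded, so both spectral sequences converge, even though the complexes are unbounded. Thus $\HH^*(\cG)=0$, and
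\begin{equation}\label{eq:upper}
\dim\HH^0(\cG_{<a})=\dim\HH^{-1}(\cG/\cG_{<a})\leq\sum_{l=0}^k h^l\big((\cG/\cG_{<a})^{-1-l}\big).
\end{equation}

The cocycle $u$ induces a map $H^0(\cL)\to\HH^0(\cG_{<a})$, $s\mapsto[s\otimes u]$. We claim that it is injective. Suppose that $s\neq 0$ lies in its kernel. Then $s\otimes u$ is a coboundary on each open set of the cover, and hence in every fibre. As $Z'$ is integral and $g$ is surjective, there is a closed point $z$ such that $s(z)\neq 0$ and $g(z)=[\xi]$ lies in the open subset of the statement. Then $u$ is a coboundary in $F_{<a}(\xi)$, a contradiction.

So $h^0(\cL)$ is at most the right side of \eqref{eq:upper}. We now let $q$ tend to infinity and apply Proposition~\ref{prop:lines} to $\cL$ and to the finitely many bundles \eqref{eq:summand} with $n=-1-l$. This gives
$$e\Big(\frac q2\Big)^k\prod_i\rho_i\;\leq\; e\Big(\frac q2\Big)^k\sum_{c\geq a}\dim H^c\sum_{\substack{0\leq l\leq k\\ c+l\ {\rm odd}}}\ \prod_i|\rho_i-c-l-1|\;+\;O(q^{k-1}).$$
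Dividing by the left side and passing to the limit, we obtain \eqref{eq:main}.
\end{proof}

We use two choices of $P$. The first recovers a classical bound, see \cite{AP,ABI}.

\begin{proposition}\label{prop:width}
An admissible complex on $r\geq 2$ variables has width at least $r$.
\end{proposition}

\begin{proof}
Shift the grading so that the lowest degree of $H$ is $0$, and choose $u\neq 0$ in $H^0$. The differential of $F_{<1}$ is zero, so Proposition~\ref{prop:ineq} applies with $a=1$, $Z=\PP^{r-1}$ and $k=r-1$. Take $\rho_i=2i$. If the width were at most $r-1$, each number $c+l+1$ in \eqref{eq:main} would be even and would lie between $2$ and $2r-1$. It would be a root of $P$, and \eqref{eq:main} would read $1\leq 0$.
\end{proof}

\begin{proposition}\label{prop:cheb}
Under the hypotheses of Proposition~\ref{prop:ineq}, suppose that $H^{>w}=0$. Then
$$\rk F\;\geq\;\frac1{2(k+1)}\,\exp\Big(2k\sqrt{\frac a{w+k+1}}\,\Big).$$
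\end{proposition}

\begin{proof}
We have $a\leq w$, since $u$ is a coboundary in every $F(\xi)$ with $\xi\neq 0$. Set $b=w+k+1$. Let $T_k$ be the Chebyshev polynomial, defined by $T_k(\cos\vartheta)=\cos k\vartheta$, and put
$$P(x)=T_k\Big(\frac{b+a-2x}{b-a}\Big)\Big/\,T_k\Big(\frac{b+a}{b-a}\Big).$$
This polynomial has $k$ roots in $(a,b)$, and $P(0)=1$. Its numerator has absolute value at most $1$ on $[a,b]$. From $T_k(y)\geq\frac12(y+\sqrt{y^2-1})^k$ for $y\geq 1$, we get
$$T_k\Big(\frac{b+a}{b-a}\Big)\geq\frac12\Big(\frac{1+\sqrt{a/b}}{1-\sqrt{a/b}}\Big)^k\geq\frac12\exp\big(2k\sqrt{a/b}\,\big).$$
All the numbers $c+l+1$ in \eqref{eq:main} lie in $[a,b]$. Therefore
$$1\leq 2(k+1)\exp\big(-2k\sqrt{a/b}\,\big)\,\rk F.\qedhere$$
\end{proof}

\section{Proof of Theorems \ref{thm:top} and \ref{thm:alg}}\label{sec:proof}

We first bound the reach outside a subset of small dimension.

\begin{proposition}\label{prop:short}
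Let $F$ be an admissible complex on $r$ variables, of rank $\beta$ and width $w$, and let $1\leq k<r$. Set
$$\theta=\Big(\frac{\ln\big(2(k+1)\beta^2\big)}{2k}\Big)^2 .$$
There is a linear subspace of $K^r$, of dimension $r-k$, at each non-zero point of which $\lambda(\xi)\leq 2\theta w$.
\end{proposition}

\begin{proof}
Consider $G=\End_R(F)=R\otimes\End(H)$, with the graded commutator $[d,-]$ as differential. The degree $j$ part of $\End(H)$ consists of the maps raising degrees by $j$. Thus $G$ is a minimal complex of rank $\beta^2$, with no generator of degree greater than $w$. It is admissible because $G(\xi)=\End(F(\xi))$. The identity is a cocycle of degree $0$ in $\End(H)$. For an integer $a\geq 1$, it is a coboundary in $G_{<a}(\xi)$ if, and only if, $\lambda(\xi)<a$.

Let $a$ be the least integer greater than $2\theta w$, and let $S\subset\PP^{r-1}$ be the constructible set where $\lambda\geq a$. Suppose that $S$ has dimension at least $k$. It then contains a non-empty open subset of an irreducible closed subvariety of dimension $k$. By Proposition~\ref{prop:width} we have $k+1\leq r\leq w$, so $a/(w+k+1)>\theta$. Proposition~\ref{prop:cheb}, applied to $G$ and $u={\rm id}$, now gives
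$$\beta^2>\frac1{2(k+1)}\exp\big(2k\sqrt\theta\,\big)=\beta^2,$$
which is absurd.

The closure of $S$ has therefore dimension at most $k-1$, and a general projective subspace of dimension $r-k-1$ does not meet it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Set $f(r)=r^3/(4000(\ln r)^2)$. By Proposition~\ref{prop:red}, it is enough to show that an admissible complex $F$ on $r\geq 2$ variables has rank $\beta\geq f(r)$. We argue by induction on $r$. For $2\leq r<30$ we have $f(r)\leq r$, and Proposition~\ref{prop:reach}(1) applies.

Let $r\geq 30$. We may assume that $\beta\leq r^3$. Put $k=\lfloor r/5\rfloor$ and $r'=r-k$, so that
$$k\geq r/6,\qquad 2(k+1)\leq r,\qquad 4r/5\leq r'<r.$$
The number $\theta$ of Proposition~\ref{prop:short} then satisfies
\begin{equation}\label{eq:theta}
\theta\leq\Big(\frac{7\ln r}{2k}\Big)^2\leq 441\,\frac{(\ln r)^2}{r^2}.
\end{equation}
We restrict the entries of $d$ to the subspace given by that proposition. This yields an admissible complex $F'$ on $r'$ variables, with the same space $H$, whose reach is everywhere at most $L=2\theta w$.

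\medskip
\textsl{Case 1: two consecutive degrees occurring in $H$ differ by more than $L$.}

By Proposition~\ref{prop:reach}(2), $F'$ is an extension of two admissible complexes on $r'$ variables. The induction hypothesis gives
$$\beta\geq 2f(r')\geq 2\,(4/5)^3f(r)\geq f(r).$$

\medskip
\textsl{Case 2: consecutive degrees occurring in $H$ differ by at most $L$.}

Let $c_1$ be the lowest degree of $H$. As long as possible, let $c_{i+1}$ be the least degree occurring in $H$ which is greater than $c_i+2L$. Then $c_{i+1}\leq c_i+3L$. If the process stops at $c_m$, the highest degree of $H$ is at most $c_m+2L$. Hence $w\leq 3Lm$, that is, $m\geq 1/(6\theta)$.

The intervals $[c_i-L,c_i+L]$ are disjoint. By Proposition~\ref{prop:reach}(1), each of them carries more than $r'$ generators. With \eqref{eq:theta}, we conclude that
$$\beta\geq m\,r'\geq\frac{4r}{30\,\theta}\geq\frac{4}{30\cdot 441}\cdot\frac{r^3}{(\ln r)^2}\geq f(r).\qedhere$$
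\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
The algebra $R=H^*(B;\Q)$, with zero differential, is a Sullivan model of $B$. The algebra $M=A_{PL}(E)$ is thus a differential graded $R$-module. Since $B$ is simply connected and of finite rational type, $\Tor^R(M,\Q)\cong H^*(X;\Q)$, see \cite[Section~15]{FHT}. Theorem~\ref{thm:alg} gives the inequality.

For a torus action, each component of $X$ is invariant, so we may suppose $X$ connected. We use the Borel fibration $X\to X_{T^r}\to BT^r$. As the isotropy groups are finite, $H^*(X_{T^r};\Q)\cong H^*(X/T^r;\Q)$ is finite dimensional.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conn}]
Proposition~\ref{prop:red} gives an admissible complex $F$ whose space $H$ has the graded dimension of $H^*(X;\Q)$. If $u$ generates $H^0$, then $F_{<q}=R\,u$ has zero differential. We apply Proposition~\ref{prop:cheb} with $a=q$, $w=n$ and $Z=\PP^{r-1}$.
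\end{proof}

\begin{example}
Let $\mathfrak n$ be a finite dimensional nilpotent Lie algebra over a field, with centre $\mathfrak z$ of dimension $r\geq 2$. Its cochain algebra is the Koszul complex of $C^*(\mathfrak n/\mathfrak z)$ on the $r$ cocycles of degree $2$ which define the central extension. Theorem~\ref{thm:alg} gives $\dim H^*(\mathfrak n)\geq r^3/(4000(\ln r)^2)$, whatever the nilpotency class. For class two in characteristic zero, the value $2^r$ is due to C.~Deninger and W.~Singhof \cite{DS}.
\end{example}

\section{Cohomology of $\cF_*(X,Y,*)$ when $\dim(X)\leq\conn(Y)$}\label{sec:map}

Let $X$ be a finite connected nilpotent complex of dimension $n\geq 1$, and let $Y$ be an $n$-connected complex of finite type with finite dimensional rational homotopy. We denote by $\cF_*(X,Y,*)$ the component of the constant map in the space of pointed maps, and we set
$$r=\dim H^n(X;\Q)\cdot\dim\big(\pi_*(Y)\otimes\Q\big).$$
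We consider the case where $\cF_*(X,Y,*)$ has no rational homotopy in even degrees, so that its rational cohomology is finite dimensional. This happens, for instance, when $X$ has only even cells and $Y$ has only odd rational homotopy. If the mapping space is an $H$-space, as in the situations studied in \cite{FT}, its cohomology is an exterior algebra on at least $r$ generators. Without any $H$-space structure, we have:

\begin{theorem}\label{thm:map}
If $\cF_*(X,Y,*)$ has no rational homotopy in even degrees and $r\geq 2$, then
$$\dim H^*(\cF_*(X,Y,*);\Q)\;\geq\;\frac{r^3}{4000\,(\ln r)^2}\,.$$
\end{theorem}

\begin{proof}
Let $(\land V,d)$ be the minimal model of $Y$, and let $(A,d_A)$ be a finite dimensional commutative model of $X$ with $A^0=\Q$ and $A^{>n}=0$. Write $A^+=C\oplus S$, where $S$ is a complement of $d_A(A^{n-1})$ in $A^n$ and $C$ contains the image of $d_A$. This is a decomposition of complexes, with $S\cong H^n(X;\Q)$ and $A^+\cdot S=0$. Choose a homogeneous basis $(a_s)$ of $A^+$ adapted to it, and let $(a^s)$ be the dual basis.

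By Haefliger's theorem \cite{Hae}, in the form recalled in \cite[Section~4]{FT}, the mapping space has the Sullivan model $(\land((A^+)^\vee\otimes V),D)$. Here $D$ is the unique differential for which the algebra map given by $\varphi(v)=\sum_s a_s\otimes(a^s\otimes v)$ commutes with differentials. No truncation is needed, since all generators have positive degree. Explicitly,
$$\sum_s(-1)^{|a_s|}a_s\otimes D(a^s\otimes v)=\varphi(dv)-\sum_s d_Aa_s\otimes(a^s\otimes v).$$
As $dv$ is decomposable, $A^+\cdot S=0$ and $d_AS=0$, no generator from $S^\vee\otimes V$ occurs on the right. The model is therefore of the form
$$M\otimes\land(x_1,\dots,x_r),\qquad M=(\land(C^\vee\otimes V),D),\qquad Dx_i\in M,$$
where $(x_i)$ is a basis of $S^\vee\otimes V$.

The linear part of $D$ is dual to $d_A$, up to sign. Its cohomology is $(H(C)^\vee\otimes V)\oplus(S^\vee\otimes V)$, and by hypothesis it lies in odd degrees. Thus the $x_i$ have odd degree, and the minimal model of $M$ is an exterior algebra on finitely many generators. In particular $0<\dim H(M)<\infty$.

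We make $M$ a module over $R=\Q[t_1,\dots,t_r]$ by $t_i\mapsto Dx_i$. The model above is then the Koszul complex which computes $\Tor^R(M,\Q)$, and Theorem~\ref{thm:alg} applies.
\end{proof}

\end{document}
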